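\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=4cm,bottom=4cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\Ar}{\operatorname{Area}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\title{Anisotropic curvature flow of immersed curves\\ through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the anisotropic or crystalline curvature flow of a closed planar curve of finite length has a unique global solution through singularities, which depends continuously on the curve and on the norm. We also give a sharp description of the set of singular times.
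\end{abstract}

\tableofcontents

\section{Introduction}

We study the motion by anisotropic curvature of closed planar curves which are allowed to cross themselves. The evolution law is
\begin{equation}\label{eq}
u_t^\perp=\varphi^\circ(\nu)\,\kappa_\varphi\,\nu ,
\end{equation}
where $\varphi$ is an arbitrary norm on $\R^2$, $\varphi^\circ$ is the dual norm, $\nu$ is the unit normal and $\kappa_\varphi$ is the anisotropic curvature. Mercier, Novaga and Pozzi \cite{MNP} proved short-time existence for $\varphi$-regular initial curves, and left uniqueness open. Their solutions become singular in general, because small loops shrink before the rest of the curve does. We show that the evolution continues in exactly one way until the curve disappears.

For smooth and elliptic norms, Angenent \cite{An90,An91} and Oaks \cite{Oaks} showed that at a singular time the curve loses a self-intersection or shrinks to a point, and that the flow can be restarted, with finitely many singular times in all. For the Euclidean norm, other continuations were constructed by Altschuler and Grayson \cite{AG} and by Deckelnick \cite{De}, who bounded the dimension of the singular times by $1/2$. Jordan curves of finite length were treated by Lauer \cite{La}. The estimates in the smooth theory depend on the ellipticity.

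For crystalline norms and polygonal curves, \eqref{eq} is a system of ordinary differential equations, for which we refer to \cite{GiGu,And,Ish}. For general norms and embedded curves, regular solutions exist for a short time \cite{CN} and are unique \cite{BN}, and there are global weak solutions, unique up to fattening \cite{GG,CMP}. These theories rest on the inclusion principle for sets, and do not apply to immersed curves.

Our aim is a global theory for every norm and every closed curve of finite length. We replace inclusion by the \emph{homotopy area} $\delta(u,\tilde u)$, the least area swept by a homotopy from $u$ to $\tilde u$. A \emph{generalized flow} is a family of curves, absolutely continuous with respect to $\delta$, which solves \eqref{eq} in the regular sense near almost every time before its extinction. Theorem~\ref{main} states that every curve generates exactly one generalized flow, that $\delta$ is nonincreasing along any two of them, and that they depend continuously on the norm. To our knowledge, the contraction property and the resulting stability past singularities are new for the Euclidean norm as well.

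The singular times form a null set, and the lengths of the regular time intervals have summable square roots. Theorem~\ref{sharp} shows that this is optimal: for the square anisotropy, every compact set of positive times with these properties occurs, starting from a $\varphi$-regular curve. Thus the finiteness theorem of Angenent and Oaks fails for general norms. Finally, Theorem~\ref{loops} bounds the first singular time from below in terms of the areas of the loops of the initial curve only.

Several ideas come from elsewhere. The homotopy area was studied in \cite{CW,Nie}. The use of the Gauss--Bonnet formula to follow a least area under a flow appears in \cite{Ham,Per}, and our combinatorial version is the weight test for van Kampen diagrams \cite{Ger}. The combination of swept area and angle in Lemma~\ref{interior} is the anisotropic form of a quantity used by Neves \cite{Ne} and by Sobnack and Topping \cite{ST}. The passage from an energy bound to regularity at most times follows Leray \cite{Le}, and the comparison of a curve with its translates goes back to Grayson \cite{Gr}.

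\smallskip
Section~\ref{s2} contains the definitions. In Section~\ref{s3} we prove, for smooth norms, a curvature estimate which does not depend on the ellipticity, and the contraction property. Section~\ref{s4} deals with general norms and contains the main theorem. Section~\ref{s5} is devoted to the singular times.

\section{Notation and preliminary definitions}\label{s2}

A \emph{curve} is a Lipschitz map $u:S^1=\R/\mathbb Z\to\R^2$, possibly constant, considered up to monotone reparametrization. Arcs are taken on its periodic extension to $\R$. We write $s$ for the arc-length, $\tau=(\cos\theta,\sin\theta)$ for the unit tangent, $\nu=\tau^\perp$ for its anticlockwise rotation, $\kappa=\theta_s$, and $a\wedge b=a^\perp\cdot b$.

\subsection{Anisotropies}

Given a norm $\varphi$, we set
\[
W=\{\varphi\le1\},\quad m=|W|,\quad \phi(\theta)=\varphi^\circ(\nu),\quad d\sigma=\phi\,ds,\quad L(u)=\int_u d\sigma .
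\]
A linear change of coordinates preserves \eqref{eq} and multiplies $m$, $L$ and all areas by the same factor. By John's theorem we may therefore assume that $\varphi$, and all norms close to it, satisfy
\begin{equation}\label{john}
B_1\subset W\subset B_2 .
\end{equation}
Constants are uniform among such norms unless otherwise stated. We call $\varphi$ \emph{smooth and elliptic} if $\phi\in C^\infty$ and $\phi+\phi''>0$. Such norms are dense.

Let $N:\R\to\partial W$ be a parametrization with $N\wedge N'=1$. It has period $2m$, and $|N'|\le1$. The pairs $(\theta,\Theta)$ with $N(\Theta)\in\partial\varphi^\circ(\nu)$ form, modulo $2m$ in $\Theta$, a maximal monotone graph $\G$. Since $\varphi$ is even, $\G$ is invariant under translation by $(\pi,m)$. In the smooth and elliptic case $\Theta$ is a function of $\theta$, and $d\Theta=\phi(\phi+\phi'')\,d\theta$ is a measure on the circle of directions which gives mass $m$ to every half circle.

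\subsection{The homotopy area}

An arc is an \emph{$\alpha$-graph}, with $0<\alpha<1$, if $\tau\cdot e\ge\alpha$ a.e.\ on it for some unit vector $e$. An \emph{$(\alpha,\rho)$-curve} is a nonconstant curve all of whose arcs of length $\rho$ are $\alpha$-graphs.

\begin{defi}
The \emph{homotopy area} $\delta(u,\tilde u)$ is the infimum of $\int|\det DH|$ over the Lipschitz maps $H:S^1\times[0,1]\to\R^2$ with $H(\cdot,0)=u$ and $H(\cdot,1)=\tilde u$. We denote by $\X$ the metric space obtained by identifying curves with $\delta=0$, by $o\in\X$ the class of the constant curves, and we set $\Ar(u)=\delta(u,o)$.
\end{defi}

The linear homotopy gives
\begin{equation}\label{lin}
\delta(u,\tilde u)\le\|u-\tilde u\|_\infty\max\{L(u),L(\tilde u)\}.
\end{equation}
Hence the curves in a fixed ball with a fixed bound on the length form a compact subset of $\X$. The identification erases pieces which are run forth and back, but it loses nothing on regular curves.

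\begin{lem}\label{rigid}
Let $u,\tilde u$ be $(\alpha,\rho)$-curves. Then $\Ar(u)>0$, and $\delta(u,\tilde u)=0$ only if $u=\tilde u$.
\end{lem}

\begin{proof}
Take a square grid of mesh $h<\alpha\rho/6$, translated so that the curves avoid its vertices and meet its lines finitely many times. The cells visited by a curve form a closed walk in the dual graph. Its cyclic reduction is an invariant of free homotopy in the complement of the vertices. A homotopy of small area misses a point close to each vertex, and after composition with a homeomorphism supported away from the curves it misses the vertices themselves. So curves with $\delta=0$ have the same reduced walk.

Call an arc of $u$ trivial if its walk lifts to a closed walk in the covering tree. Its endpoints lie in one cell, so its length is either at most $2h/\alpha$ or larger than $\rho$. The second case does not occur. Indeed, it is excluded for an arc contained in a cell, and any other trivial arc splits into at most three trivial arcs with fewer steps. We conclude by induction, since $6h/\alpha<\rho$.

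It follows that the reduced walk is not empty, so that $\Ar(u)>0$. Moreover $u$ is a concatenation of trivial arcs, one for each cell of the reduced walk, and the same holds for $\tilde u$. If $\delta(u,\tilde u)=0$, the two curves thus have parametrizations at distance $O(h/\alpha)$, and we let $h\to0$.
\end{proof}

\subsection{Regular and generalized flows}

\begin{defi}\label{defreg}
A family of curves $u(t)$, with $t$ in an open interval, is a \emph{regular flow} if near each time it has a Lipschitz parametrization $u(p,t)$ such that
\begin{itemize}
\item for every $t$ there is a field $n(\cdot,t)$ with $n\in\partial\varphi^\circ(\nu)$ a.e.\ and $|n_s|\le C$;
\item $u_t\cdot\nu=-(n_s\cdot\tau)\,n\cdot\nu$ almost everywhere;
\item every $(p,t)$ has a neighborhood in which $u_p\cdot e\ge c$ a.e., for some unit vector $e$ and some $c>0$.
\end{itemize}
\end{defi}

The first two conditions are those of a $\varphi$-regular flow in \cite{MNP}. The third says that the curve is locally a graph in a direction which can be kept for a short time. By Proposition~\ref{time} below, the flows constructed in \cite{MNP} have this property.

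Write $n=N(\Theta)$. Since $n_s$ is parallel to $\tau$ \cite[Lemma~1]{MNP}, the normal velocity is $n\wedge n_s=\Theta_s$. For a local graph $y(x,t)$ the equation becomes
\begin{equation}\label{graph}
y_t=\Theta_x,\qquad(\arctan y_x,\Theta)\in\G .
\end{equation}

\begin{defi}
A \emph{generalized flow} is an absolutely continuous map $u:[0,\infty)\to\X$ such that, for almost every $t$, either $u(t)=o$ or $u$ is represented by a regular flow near $t$. Its \emph{extinction time} is $T=\inf\{t:u(t)=o\}$. Its \emph{singular set} $\Sigma$ consists of the times in $(0,T]$ near which it is not represented by a regular flow.
\end{defi}

By Lemma~\ref{rigid} the regular representative is unique. Absolute continuity says that no area is swept during the singular times.

\section{Smooth and elliptic anisotropies}\label{s3}

In this section $\varphi$ is smooth and elliptic. A smooth immersed curve then has a smooth evolution, and the curvature is unbounded if the maximal time is finite (see \cite{An90} and \cite[Theorem~1 and Proposition~2]{MNP}). We put $k=\kappa_\varphi=(\phi+\phi'')\kappa=\Theta_\sigma$ and parametrize the flow by $u_t=kN(\Theta)$, so that $|u_t|\le2|k|$. With $a=\phi^3(\phi+\phi'')$, a direct computation gives
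\begin{equation}\label{evol}
u_t=a\,u_{\sigma\sigma},\qquad\Theta_t=a\,\Theta_{\sigma\sigma},\qquad\partial_t\,d\sigma=-k^2d\sigma .
\end{equation}
For a graph, \eqref{graph} reads $y_t=g(y_x)y_{xx}$, where $g>0$ does not depend on the orientation. We never use bounds on $a$ or $g$. We also note that
\begin{equation}\label{osc}
\text{an arc on which $\operatorname{osc}\Theta\le1/2$ is a $1/4$-graph.}
\end{equation}
Indeed, any value $N_0$ of $N$ on the arc satisfies $N_0\cdot\nu\ge\phi-1/2\ge1/2$ and $|N_0|\le2$.

\subsection{A uniform curvature estimate}

We use Sturm's principle in the following elementary form.

\begin{lem}\label{trace}
\textup{(i)} Let $f(p,t)$ be a smooth solution of $f_t=b_2f_{pp}+b_1f_p$ with $b_2>0$, and let $\lambda$ be a regular value of $f$. A point where $f=\lambda$ and $f_p\neq0$ can be followed backward in time along a smooth path of such points, until the path leaves the domain.

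\textup{(ii)} Let $u$ be a smooth flow, let $h\ge0$, and let $v$ be a regular value of $(p,q,t)\mapsto u(q,t+h)-u(p,t)$. A preimage of $v$ at which the two tangents are not parallel can be followed backward in time along a smooth path of such preimages.
\end{lem}

\begin{proof}
At a point of $\{f=\lambda\}$ with $f_p=0$ we have $f_t=b_2f_{pp}\neq0$, so the time has a strict local maximum there along the level set. The backward continuation given by the implicit function theorem cannot end at such a point. For (ii), near a tangency we write $u(t+h)-v$ and $u(t)$ as graphs. Their difference $z$ satisfies $z_t=gz_{xx}\ne0$ at the tangency, and the same argument applies.
\end{proof}

By Sard's theorem, (i) has the following consequence on $[p_-,p_+]\times[0,\ell]$:
\begin{equation}\label{mono}
\begin{gathered}
\text{if $f(\cdot,0)$ is increasing and $f(p_-,t)<f(p_0,\ell)<f(p_+,t)$ for all $t$,}\\
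\text{then $f_p(p_0,\ell)\ge0$.}
\end{gathered}
\end{equation}

\begin{lem}\label{interior}
For every $\alpha$ there is $K_\alpha\ge1$ with the following property. Let $u$ be a smooth flow on $[0,\ell]$, and let $d\ge\sqrt\ell$ satisfy $|u(p,t)-u(p,0)|\le d$ for all $p,t$. If $\tau\cdot e\ge\alpha$ on the arc of $u(0)$ of length $K_\alpha d$ centered at $p_0$, then
\[
\tau(p_0,\ell)\cdot e\ge\alpha/2,\qquad|k(p_0,\ell)|\le K_\alpha/\sqrt\ell .
\]
\end{lem}

\begin{proof}
Choose coordinates with $e=(1,0)$ and $u(p_0,\ell)=0$, and write $\alpha=\sin2\omega$ with $\omega<\pi/4$. The functions $(\cos\omega,\pm\sin\omega)\cdot u$ solve the linear equation in \eqref{evol}. At time $0$ they increase along the arc at rate at least $\sin\omega$. If $K_\alpha\sin\omega>8$, then \eqref{mono} applies at every point of the middle half of the arc and at every time. There we obtain $|\theta|\le\pi/2-\omega$, which gives the first claim.

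For $K_\alpha$ large this middle half contains a graph $y(x,t)$ over $Q=[-\sqrt\ell,\sqrt\ell]\times[0,\ell]$, with $|y_x|\le\cot\omega$. In the rest of the proof $C$ depends only on $\alpha$. We may assume $|\Theta|\le m$ on $Q$. By \eqref{graph}, the integral of $y(\cdot,t)$ changes at rate at most $2m$. As $y(0,\ell)=0$, it follows that $|y|\le C\sqrt\ell$ on $Q$.

Define $w$ by $w_x=y$, $w_t=\Theta$, $w(0,0)=0$, and let
\[
f=2t\Theta+xy-2w .
\]
Then $|f|\le C\ell$, $f_x=2t\Theta_x+xy_x-y$, and
\[
f_t=2t\Theta_t+xy_t=g\,(2t\Theta_{xx}+xy_{xx})=g\,f_{xx}.
\]
In particular $|f_x(\cdot,0)|\le C\sqrt\ell$. Hence \eqref{mono} applies to $C'\sqrt\ell\,x\pm f$ at $(0,\ell)$ for a suitable $C'$, and gives $2\ell|\Theta_x(0,\ell)|\le C'\sqrt\ell$. Finally $|k|\le|\Theta_x|$.
\end{proof}

\begin{prop}\label{time}
The flow of a smooth $(\alpha,\rho)$-curve exists on $[0,c_\alpha\rho^2]$, and there
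\[
|k|\le2K_\alpha/\sqrt t,\qquad|u(p,t)-u(p,0)|\le8K_\alpha\sqrt t .
\]
If $\tau\cdot e\ge\alpha$ on an initial arc of length $\rho$, then $\tau\cdot e\ge\alpha/2$ on its middle half during this time.
\end{prop}

\begin{proof}
Up to time $\ell$, the first bound implies the hypothesis of Lemma~\ref{interior} with $d=8K_\alpha\sqrt\ell$, provided $K_\alpha d\le\rho/2$. The lemma then improves the first bound by a factor of two. So the bound persists, the curvature cannot blow up, and the lemma also gives the last statement.
\end{proof}

\subsection{Contraction of the homotopy area}

\begin{prop}\label{contr}
If $u,\tilde u$ are smooth flows, then $\delta(u(t),\tilde u(t))$ and $\Ar(u(t))+2mt$ are nonincreasing.
\end{prop}

\begin{proof}
We first consider two smooth families of immersed curves, moving with arbitrary normal velocities $V$, at a time when their union has only transversal double points. We show that the upper right derivative of $\delta$ satisfies
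\begin{equation}\label{dini}
D^+\delta\le\int_{u}|V-\Theta_s|\,ds+\int_{\tilde u}|V-\Theta_s|\,ds .
\end{equation}

\step{1: counting preimages} Add to the curves a fixed fine square grid, in general position, which fills a large square. We obtain a planar graph $G$ whose bounded faces $f$ are piecewise smooth Jordan domains. Call a family of integers $(n_f)$ admissible if there are a smooth homotopy $H$ from $u$ to $\tilde u$ and regular values $x_f\in f$ of $H$ with exactly $n_f$ preimages. Then
\begin{equation}\label{count}
\delta(u,\tilde u)=\min\Big\{\sum_fn_f|f|:(n_f)\text{ admissible}\Big\}.
\end{equation}
Indeed, smooth homotopies suffice to compute $\delta$, so the area formula gives $\ge$. For the converse, compose $H$ with a Lipschitz map which fixes $G$, stretches a small disc around each $x_f$ onto $f$, and sends the rest of the plane into $G$.

Fix a minimizing $(n_f)$, with its $H$ and $x_f$. At nearby times the configuration is diffeomorphic to the present one, so $(n_f)$ remains admissible and
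\begin{equation}\label{var}
D^+\delta\le\sum_fn_f\,\frac{d}{dt}|f| .
\end{equation}

\step{2: a graph on the sphere} Draw the dual graph $G^*$ with vertices $x_f$, using rays to infinity across the sides of the large square, with all edges transversal to $H$. The set $H^{-1}(G^*)$ consists of circles, which we discard, and of a finite graph. Collapsing each boundary circle of the annulus to a point, we get a graph $\Gamma$ on the sphere. It has two \emph{special} vertices, and $n_f$ \emph{ordinary} vertices over each $x_f$. Every edge of $\Gamma$ is mapped into the dual edge $e^*$ of some edge $e$ of $G$.

No edge of $\Gamma$ joins two vertices over the same $x_f$. Otherwise $H$ would have opposite orientations at its two ends. The boundary of a thin neighborhood of this edge would then be mapped to a loop contractible in the complement of all the points $x_{f'}$. Redefining $H$ in the neighborhood would lower $n_f$ by two, against minimality.

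Consequently, if $e$ separates $f$ and $f'$, the edges over $e^*$ match the preimages of $x_f$ with those of $x_{f'}$, apart from at most one edge which ends at a special vertex. Thus $|n_f-n_{f'}|\le1$ if $e$ lies on one of the curves. Set
\[
\omega_f=\int_{\partial f}d\Theta,
\]
where we integrate anticlockwise over the smooth sides of $f$. The grid contributes nothing to $\omega_f$. Since $\varphi$ is even, $-\omega_f$ is the derivative of $|f|$ when both curves move by \eqref{eq}. By \eqref{var}, inequality \eqref{dini} follows once we show that $\sum n_f\omega_f\ge0$.

\step{3: Gauss--Bonnet} We measure angles with $d\Theta$. The tangent of $\partial f$ turns once, so
\begin{equation}\label{gb}
\omega_f=2m-\sum_{\text{corners of }f}(m-\text{interior angle}).
\end{equation}
Two consecutive edges at a vertex of $\Gamma$ form a \emph{corner} of $\Gamma$. At an ordinary vertex it corresponds to a corner of $f$, and we give it the same angle. At a special vertex it corresponds to a passage of the curve through a vertex of $G$, and we give it the angle $m$.

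Consider a boundary component of a thin neighborhood of $\Gamma$. We claim that the angles of its corners add up to at least $2m$. Each side of $e^*$ determines an endpoint of $e$. So the boundary component determines a vertex $z$ of $G$ and a closed walk on the edges issuing from $z$. At an ordinary corner the walk rotates across a face. At a special corner it jumps to the opposite edge. By Step 2, two consecutive ordinary corners cross different faces, hence rotate in the same direction. If there is no special corner, the walk makes at least one full turn. If there is exactly one, the ordinary corners make at least a half turn. If there are two or more, these alone give $2m$. The claim follows.

Let $\Gamma$ have $\mathsf V$ vertices, $\mathsf E$ edges and $\mathsf c\ge1$ components, and let $\mathsf F$ be the number of boundary components. There are $2\mathsf E$ corners, and $\mathsf V-\mathsf E+\mathsf F=2\mathsf c$. Summing \eqref{gb}, we find
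\[
\sum_fn_f\omega_f=2m(\mathsf V-2)-2m\mathsf E+\sum\text{angles}\ \ge\ 2m(2\mathsf c-2)\ \ge\ 0 .
\]
For $\Ar(u)$ the annulus is replaced by a disc. There is one special vertex, and the same computation gives $\sum n_f\omega_f\ge2m$.

\step{4: general position} Add to $u$ and $\tilde u$ two time-independent $\R^2$-valued trigonometric polynomials of degree one in $p$, with small coefficients $\xi$. Such polynomials interpolate arbitrary values at any three points. By Sard's and Fubini's theorems, for almost every $\xi$ the perturbed curves have only transversal double points at almost every time. On compact time intervals they satisfy $|V-\Theta_s|\le C|\xi|$, with $C$ depending on the two flows, and their distance $\delta$ is Lipschitz in time. We integrate \eqref{dini} and let $\xi\to0$. The argument for $\Ar(u)$ is the same.
\end{proof}

\section{General anisotropies}\label{s4}

From now on $\varphi$ is an arbitrary norm, and $\varphi_j\to\varphi$ are smooth and elliptic.

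\subsection{Regular flows}

\begin{prop}\label{limit}
Let $u_j$ be the $\varphi_j$-flows of smooth $(\alpha,\rho)$-curves with bounded lengths, contained in a fixed ball. After reparametrization, a subsequence converges uniformly on $[0,c_\alpha\rho^2]$, and the limit is a regular flow on $(0,c_\alpha\rho^2)$.
\end{prop}

\begin{proof}
We argue as in \cite[Theorem~2]{MNP}. Parametrize $u_j$ with constant speed at the final time. By \eqref{evol} and Proposition~\ref{time}, away from $t=0$ the maps $u_j$ are equi-Lipschitz, they satisfy the third condition of Definition~\ref{defreg} uniformly, and $\Theta_j$ and $(\Theta_j)_p$ are locally bounded for a suitable choice of the lifts. Together with the bound on the displacement, this gives a subsequence for which $u_j\to u$ uniformly and $\Theta_j\to\Theta$ weakly$*$.

In a graph chart $y_j\to y$ uniformly, hence $y_t=\Theta_x$. An integration by parts in $x$ shows that $\Theta_j(y_j)_x$ converges weakly to $\Theta y_x$. Since the monotone graphs $\G_j$ converge to $\G$, Minty's argument gives $(\arctan y_x,\Theta)\in\G$ almost everywhere. At the exceptional times we take for $\Theta(\cdot,t)$ the uniform limit of a subsequence of $\Theta_j(\cdot,t)$.
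\end{proof}

\begin{prop}\label{contr2}
The conclusions of Proposition~\ref{contr} hold for regular flows.
\end{prop}

\begin{proof}
Let $\tilde u$ be a regular flow and fix a time $t_0$. Choose $\alpha,\rho$ so that every arc of $\tilde u(t_0)$ of length $2\rho$ is an $\alpha$-graph in the direction of one of the charts of $\tilde u$. Mollify $\tilde u(t_0)$, and let $u$ be a limit flow given by Proposition~\ref{limit}, starting at $t_0$. It suffices to show that $u=\tilde u$ for a short time. Indeed, Proposition~\ref{contr} and \eqref{lin} then give the two inequalities to the right of every $t_0$, and both quantities are continuous.

Glue small discs centered along $\tilde u(t_0)$ whenever their centers have nearby parameters. This gives a flat surface in which the curve is embedded, and to which both flows lift for a short time. By Proposition~\ref{time}, a neighborhood of the curve is covered by finitely many rectangles in each of which both flows are Lipschitz graphs $y,\tilde y$ solving \eqref{graph}. We lift $\Theta$ and $\tilde\Theta$ with the same determination of the angle in every rectangle.

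Let $\Delta(t)$ be the area between the two curves on this surface. It is continuous, vanishes at $t_0$, and is locally Lipschitz for $t>t_0$. With a partition of unity $\zeta_i$ we have, for almost every $t$,
\[
\Delta'=\sum_i\int\operatorname{sgn}(y-\tilde y)\,\big(\zeta_i(x,y)\Theta_x-\zeta_i(x,\tilde y)\tilde\Theta_x\big)\,dx .
\]
If the curves are disjoint, this vanishes because they have the same rotation index. Otherwise it is a sum over the lenses between the curves. A lens from $P$ to $Q$ on which $y>\tilde y$ contributes
\[
(\Theta-\tilde\Theta)(Q)-(\Theta-\tilde\Theta)(P).
\]
If $\Theta(P)<\tilde\Theta(P)$, continuity in $x$ and the monotonicity of $\G$ give $y_x\le\tilde y_x$ near $P$, which is impossible. Likewise $\Theta(Q)\le\tilde\Theta(Q)$. So the contribution is nonpositive, and the case $y<\tilde y$ is symmetric. Hence $\Delta=0$.
\end{proof}

\subsection{Existence and uniqueness of generalized flows}

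Fix a closed ball $B$ containing the initial curve. For a smooth and elliptic norm, an \emph{$\eps$-flow} is a family of curves $u(t)\subset B$, $t\ge0$, with the following properties. On each interval of a locally finite partition it is a smooth flow or a constant curve. The length $L$ is nonincreasing. The jumps at the partition points, measured by $\delta$, add up to at most $\eps$.

\begin{lem}\label{epsflow}
Let the norm be smooth and elliptic. For every curve $u_0\subset B$ and every $\eps>0$ there is an $\eps$-flow with $\delta(u(0),u_0)\le\eps$ and $L(u(0))\le L(u_0)$.
\end{lem}

\begin{proof}
Let $\lambda=1+2L(u_0)/\eps$. Given a curve $w\subset B$, let $\hat w$ minimize $L(\hat w)+\lambda\,\delta(\hat w,w)$ among the curves in $B$. A minimizer exists by \eqref{lin}, and
\begin{equation}\label{cost}
\lambda\,\delta(\hat w,w)\le L(w)-L(\hat w).
\end{equation}
Suppose that $\hat w$ is not constant. Replacing an arc of length $\ell$ by its chord changes $\delta$ by at most $\ell^2$. By ellipticity it lowers $L$ by at least $c_\varphi\int|\tau-e|^2ds$, where $e$ is the direction of the chord (any unit vector if the chord is zero). Therefore
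\[
\int|\tau-e|^2ds\le\lambda\ell^2/c_\varphi
\]
on every arc of length $\ell$. Comparison with a constant curve also shows that the length of $\hat w$ is at least $1/\lambda$. By Campanato's criterion, $\tau$ is $\frac12$-H\"older continuous with a constant depending only on $\lambda$ and on the norm. So there is $\rho>0$, independent of $w$, such that all fine mollifications of $\hat w$ are $(\frac12,\rho)$-curves. Mollification does not increase $L$.

Starting from $w=u_0$, replace $w$ by a mollification of $\hat w$, run the smooth flow for the fixed time given by Proposition~\ref{time}, and repeat. If $\hat w$ is constant, keep it forever. Smooth flows stay in $B$ by the maximum principle. By \eqref{cost} the replacements cost at most $\eps/2$ in total, and the mollifications can be chosen to cost at most $\eps/2$.
\end{proof}

\begin{theo}\label{main}
For every norm $\varphi$ and every curve $u_0$ there is a unique generalized flow $u$ with $u(0)=u_0$. Moreover:
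\begin{enumerate}
\item[\textup{(i)}] If $\tilde u$ is another generalized flow, then $\delta(u(t),\tilde u(t))$ is nonincreasing.
\item[\textup{(ii)}] We have $T\le\Ar(u_0)/(2m)$, and $u(t)=o$ for $t\ge T$.
\item[\textup{(iii)}] The singular set $\Sigma$ has measure zero, and the components $I$ of $(0,T)\setminus\Sigma$ satisfy
\[
\sum_I|I|^{1/2}\le C\,L(u_0)/m
\]
with an absolute constant $C$.
\item[\textup{(iv)}] If arbitrary norms converge to $\varphi$, and curves of bounded length converge uniformly to $u_0$, then the corresponding generalized flows converge to $u$ in $\X$, uniformly in time.
\end{enumerate}
\end{theo}

\begin{proof}
\noindent{\it Step 1: uniqueness.} Along a generalized flow, $\Ar(u(t))$ is absolutely continuous. By Proposition~\ref{contr2} its derivative is at most $-2m$ at almost every time at which it is positive. This proves (ii). The function $\delta(u(t),\tilde u(t))$ is also absolutely continuous. Its derivative is nonpositive almost everywhere, by Proposition~\ref{contr2} before the first of the two extinction times, and by what we have just shown afterwards. This proves (i) and uniqueness.

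\step{2: compactness} Let $u_j$ be $\eps_j$-flows for $\varphi_j$, with $\eps_j\to0$, $\delta(u_j(0),u_0)\to0$ and $\limsup L(u_j(0))\le L_0<\infty$. By Lemma~\ref{epsflow} such flows exist with $L_0=L(u_0)$. Put $E_j(t)=\int k^2d\sigma$ on $u_j(t)$, and $E_j=0$ on constant curves. By \eqref{evol}, $\int_0^\infty E_j\,dt\le L(u_j(0))$. Using the flow itself as a homotopy, we get
\[
\delta(u_j(t_1),u_j(t_2))\le\eps_j+\int_{t_1}^{t_2}\!\!\int|k|\,d\sigma\,dt\le\eps_j+\sqrt{L(u_j(0))}\int_{t_1}^{t_2}\sqrt{E_j}\,dt .
\]
Along a subsequence $\sqrt{E_j}$ converges weakly in $L^2$, and $u_j$ converges locally uniformly to an absolutely continuous map $u:[0,\infty)\to\X$ with $u(0)=u_0$. By Proposition~\ref{contr},
\[
\Ar(u_j(t_2))\le\big(\Ar(u_j(t_1))-2m_j(t_2-t_1)\big)^++\eps_j\qquad\text{for }t_1<t_2,
\]
where $m_j$ is the area of the unit ball of $\varphi_j$. So $u$ reaches $o$ at a finite time $T$ and stays there, and the convergence is uniform on $[0,\infty)$.

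\step{3: regularity} Let $E=\liminf E_j$. By Fatou's lemma $\int E\,dt\le L_0$. Take $t_0<T$ with $E(t_0)<\infty$. For large $j$ the curve $u_j(t_0)$ is not constant. By \eqref{osc} this forces $\int|k|\,d\sigma>1/2$, so $E(t_0)>0$. Along a further subsequence $E_j(t_0)\le2E(t_0)$. By the Cauchy--Schwarz inequality and \eqref{osc}, $u_j(t_0)$ is then a $(\frac14,\rho)$-curve with $\rho=1/(16E(t_0))$.

Let $w_j$ be the smooth flow starting from $u_j(t_0)$. It exists for a time $c/E(t_0)^2$, and Proposition~\ref{contr} gives $\delta(w_j(t),u_j(t))\le\eps_j$ during this time. By Proposition~\ref{limit},
\begin{equation}\label{leray}
u\text{ is represented by a regular flow on }\big(t_0,\ t_0+c/E(t_0)^2\big).
\end{equation}
By Lemma~\ref{rigid}, this interval lies in $(0,T)$. Hence almost every point of $\Sigma$ is the left endpoint of a component of $(0,T)\setminus\Sigma$. There are countably many of these, so $|\Sigma|=0$, and $u$ is a generalized flow.

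If $(t_1,t_2)$ is such a component, \eqref{leray} gives $E(t)\ge\sqrt{c/(t_2-t)}$ almost everywhere on it. Therefore $\int_{t_1}^{t_2}E\,dt\ge2\sqrt{c\,(t_2-t_1)}$. Summing over the components proves (iii), since $L/m$ is invariant under linear changes of coordinates.

\step{4: stability} By uniqueness, every sequence as in Step 2 converges to $u$. Given data as in (iv), we can thus approximate the $j$-th generalized flow within $1/j$ by a $1/j$-flow, for a smooth and elliptic norm within $1/j$ of the $j$-th norm. These approximations form a sequence as in Step 2, and (iv) follows.
\end{proof}

\begin{rem}\rm
By (i) and (ii), the extinction times of two flows differ by at most $\delta(u_0,\tilde u_0)/(2m)$. By (iii), $\mathcal H^{1/2}(\Sigma)=0$. For a smooth and elliptic norm, any continuation which is smooth except at finitely many times, has bounded length and is continuous in $\X$ is a generalized flow, by the estimate in Step 2. All such continuations therefore coincide.
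\end{rem}

\section{Singular times}\label{s5}

\subsection{Prescribing the singular set}

\begin{theo}\label{sharp}
Let $W=[-1,1]^2$. Let $\Sigma\subset(0,\infty)$ be a nonempty compact null set, let $T=\max\Sigma$, and assume that the components $I$ of $(0,T)\setminus\Sigma$ satisfy $\sum|I|^{1/2}<\infty$. Then $\Sigma$ is the singular set of the generalized flow of a $\varphi$-regular curve.
\end{theo}

\begin{proof}
If $(0,T)\setminus\Sigma$ has a component of the form $(T',T)$, this defines $T'$. Otherwise let $T'=T$. For each component $I=(a_I,b_I)\subset(0,T')$, let $x_I$ be the sum of $2|I'|^{1/2}$ over the later components $I'\subset(0,T')$. For $t\le T'$ consider the squares
\[
Q_I(t)=\Big[x_I,\ x_I+2\sqrt{\min\{|I|,b_I-t\}}\Big]^2\quad(t<b_I),\qquad Q(t)=\big[-\sqrt{R^2-4t},\,0\big]^2,
\]
where $R^2=4T'+8(T-T')$. They form a chain along the diagonal. Let $u(t)$ run anticlockwise around this chain.

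For $t\in I$, the curve consists of the left and bottom sides of $Q(t)$, the right and top sides of $Q_I(t)$, and two monotone staircases which join them. We take $n=(-1,1)$ on the lower staircase and $n=(1,-1)$ on the upper one, and we interpolate linearly on the four sides, with the values $\pm(1,1)$ at the two free corners. The equation requires that the staircases are at rest and that a side of length $\ell$ moves inward with speed $2/\ell$. This is the case, so $u$ is a regular flow on $I$. The same field shows that $u(0)$ is $\varphi$-regular.

If $T'<T$, only $Q(T')$ is left at time $T'$. We let it shrink about its center, losing area at rate $8$, so that it disappears at time $T$. Since $|\Sigma|=0$, we have $\delta(u(t_1),u(t_2))\le8|t_1-t_2|$, and $u$ is a generalized flow. Its speed is unbounded in every left neighborhood of every point of $\Sigma$. Hence $\Sigma$ is its singular set.
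\end{proof}

\subsection{Loops and the first singular time}

A \emph{loop} of $u$ is an arc $u|_{[p,q]}$ with $0<q-p\le1$ and $u(p)=u(q)$. Its signed area is $\frac12\int_p^qu\wedge u_p$. We first show that, where a smooth flow is a graph, large curvature costs a definite amount of length.

\begin{lem}\label{needle}
There are absolute constants $c_1\le10^{-3}$, $c_2>0$ and $C_1$ with the following property. Let the norm be smooth and elliptic, let $M\ge C_1/r$, and let $u$ be a smooth flow on $J=[t_0-c_1r/M,t_0]$ with $|k|\le M$ and $|k(p_0,t_0)|=M$. Denote by $I_r$ the maximal interval containing $p_0$ on which $|u(\cdot,t_0)-u(p_0,t_0)|\le r$. If $\operatorname{osc}\theta\le\pi$ on $I_r\times J$, then $L$ decreases by at least $c_2r$ during $J\cap\{t\le t_0-M^{-2}\}$.
\end{lem}

\begin{proof}
Choose coordinates with $u(p_0,t_0)=0$ and $|\theta|\le\pi/2$ on $I_r\times J$. Then $x$ is nondecreasing on $I_r$, which is shorter than a period. Points move by at most $2c_1r$ during $J$. We take $C_1$ large whenever needed.

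\step{1: a thin tip} Let $\alpha=\sin\frac1{16}$, $\ell=4K_\alpha^2/M^2$ and $t_1=t_0-\ell$. The conclusion of Lemma~\ref{interior} fails on $[t_1,t_0]$ with $d=2M\ell$. Hence the arc of $u(t_1)$ of length $\Lambda/M$ centered at $p_0$, where $\Lambda=8K_\alpha^3$, is not an $\alpha$-graph. It contains points $p_1,q_1$ with $\theta(p_1)<-\frac\pi2+\frac18$ and $\theta(q_1)>\frac\pi2-\frac18$. After a reflection we may assume $p_1<q_1$.

Let $\omega=\frac\pi2-\frac14$. Since $N\cdot\nu\ge1$ and $|N|\le2$, the first component of $N$ is at least $1/2$ at $\theta=-\omega$ and at most $-1/2$ at $\theta=\omega$. So $\Theta$ increases by at least $1$ on $[-\omega,\omega]$. We choose regular values $\theta_-<\theta_*<\theta_+$ of $\theta$ and of $\theta(\cdot,t_1)$, and normalize $\Theta$, so that
\[
\Theta(\theta_*)=0,\qquad\pm\Theta(\pm\omega)\ge\tfrac13,\qquad\pm\theta_\pm\in\big(\tfrac\pi2-\tfrac3{16},\tfrac\pi2-\tfrac18\big).
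\]
By Lemma~\ref{trace} there are paths $p_-(t)<p_*(t)<p_+(t)$, $t\le t_1$, which end in $(p_1,q_1)$ and on which $\theta$ has these three values.

Along each path $\nu$ is constant and $|\frac d{dt}(u\cdot\nu)|\le2M$, so $|u\cdot\nu|\le3c_1r$. If $p_*$ reached an endpoint $p$ of $I_{r/2}$, then $p_-$ or $p_+$ would have crossed $p$ too. We would get $|u(p,t_0)\cdot\nu|\le5c_1r$ for two normals whose angle has sine at least $\alpha$. This contradicts $|u(p,t_0)|=r/2$. Thus $p_*(t)\in I_{r/2}$.

\step{2: the tip persists backward in time} For $p\le p_*(t)\le q$ in $I_r$ and $t\le t_1$, let
\[
Z=-\Theta(p)\Theta(q)-\frac M{100\Lambda}\big(x(q)-x(p)\big)-K\big(\sigma(q)-\sigma(p)\big),\qquad K=\frac{2m^2}r .
\]
Here $|\Theta|\le m$. We have $Z\le0$ when $p$ or $q$ equals $p_*(t)$. The same holds when one of them is an endpoint of $I_r$, because lengths decrease in time and so $\sigma(q)-\sigma(p)\ge r/2$. Also $Z(p_1,q_1,t_1)\ge1/12$. By \eqref{evol},
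\[
\big(\partial_t-a(p)\,\partial^2_{\sigma(p)}-a(q)\,\partial^2_{\sigma(q)}\big)Z=K\int_p^qk^2d\sigma\le-KL'(t).
\]
The maximum principle gives
\[
\tfrac1{12}\le\max Z(t)^++K\big(L(t)-L(t_1)\big)\qquad\text{for }t\le t_1 .
\]
If the last term reaches $1/24$, the lemma is proved. Otherwise, at each $t\le t_1$ there is a pair with $Z\ge1/24$. For this pair $|\Theta(q)|\ge1/(24m)$ and $x(q)-x(p)\le C/M$. On the arc from $p_*(t)$ to the first point where $|\Theta|=1/(24m)$ we have $|\theta|\le\omega$, so this arc has length at most $C/M$. The Cauchy--Schwarz inequality yields $\int k^2d\sigma\ge cM$. We conclude by integrating over a time at least $c_1r/(2M)$.
\end{proof}

\begin{theo}\label{loops}
Let $\varphi$ be any norm and let $u_0$ be an $(\alpha,\rho)$-curve. Then its generalized flow has a first singular time $T_1>0$, and $u_0$ has a loop whose signed area $A$ satisfies
\[
0<|A|\le2m\,T_1 .
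\]
\end{theo}

\begin{proof}
Let $u_j$ be the maximal smooth $\varphi_j$-flows of mollifications of $u_0$. Their existence times are bounded, by Proposition~\ref{contr}. Fix a small $t_*>0$ such that Propositions~\ref{time} and \ref{limit} apply on $[0,2t_*]$. For large integers $M$, let $t_j(M)$ be the first time after $t_*$ at which $\max|k|=M$. Along a subsequence $t_j(M)\to t(M)$ for every $M$. Let $T_*=\lim t(M)\ge2t_*$.

On compact subintervals of $(0,T_*)$ the curvatures are uniformly bounded. By \eqref{osc}, Proposition~\ref{limit} and Step 2 of Theorem~\ref{main}, the generalized flow $u$ is regular there. Thus $T_1\ge T_*$. Fix $t_1\in(0,t_*)$. We show that $u(t_1)$ has a loop with
\begin{equation}\label{goal}
m(T_*-t_1)\le|A|\le2m(T_*-t_1).
\end{equation}
The theorem then follows by letting $t_1\to0$. Constants below may depend on $u_0$ and $t_1$.

\step{1: a short arc which turns by more than $\pi$} Given a small $r$, let $M_1=\lceil r^{-2}\rceil$ and $M_{i+1}=M_i^2$. Apply Lemma~\ref{needle} to $u_j$ with $M=M_i$ and $t_0=t_j(M_i)$. The time intervals in its conclusion are disjoint and the length is bounded. So for some $i\le C/r$ we have $\operatorname{osc}\theta>\pi$ on $I_r\times J$. As $M$ lies in a finite set depending only on $r$, we can choose $j=j(r)\to\infty$ so that $t_0\to T_*$ as $r\to0$. We now drop the index $j$.

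We claim that there are times $t_2,t_2+h\in J$, with $h\ge0$, and $p,q\in I_{3r}$ with $|q-p|<1$, such that
\begin{equation}\label{curl}
\pi<|\theta(q,t_2+h)-\theta(p,t_2)|<2\pi,
\end{equation}
and such that either $h=0$ or $v=u(q,t_2+h)-u(p,t_2)$ satisfies $|v|\ge r$.

If $\theta(\cdot,t)$ oscillates by more than $\pi$ on $I_{3r}$ at some $t\in J$, we take $h=0$. Otherwise $I_{3r}$ is shorter than a period, and \eqref{curl} holds for some $p,q\in I_r$ and $h>0$. If $\theta(\cdot,t_2+h)$ is constant on $I_{3r}$, we move $q$ to an endpoint. If not, we move $q$ within $I_{3r}$ to a point where $\theta$ takes a nearby regular value and $\kappa\neq0$, and follow this value backward by Lemma~\ref{trace}. The path must reach an endpoint of $I_{3r}$ before going down to time $t_2$, and we stop it there. In both cases $|v|\ge r$, which proves the claim.

\step{2: following the chord} Since the tangents are not parallel, a small perturbation makes $v$ a nonzero regular value in Lemma~\ref{trace}(ii), with $|v|\le8r$, and with $|v|\ge r/2$ if $h>0$. We obtain a path $(p(t),q(t))$, $t_1\le t\le t_2$, along which the chord is $v$ and \eqref{curl} persists. Since $|v|>2Mh$, the difference $q-p$ is never an integer, so $|q-p|<1$.

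Because $u_p\wedge u_t=\Theta_p$, there is a function $\beta$ with $\beta_p=u\wedge u_p$ and $\beta_t=u\wedge u_t-2\Theta$. Along the path, set
\[
\mathcal A(t)=\beta(q,t+h)-\beta(p,t)+u(p,t)\wedge v .
\]
The two endpoints of the chord have the same velocity. Therefore
\begin{equation}\label{action}
\mathcal A'=-2\big(\Theta(q,t+h)-\Theta(p,t)\big),
\end{equation}
which has constant sign and absolute value between $2m_j$ and $4m_j$.

By \eqref{osc} and Proposition~\ref{time}, at a fixed parameter $\Theta$ changes by at most $C(1+M^2h)$ during a time $h$. As $Mh\le r$, we get
\begin{equation}\label{action2}
\mathcal A(t)=\int_{p(t)}^{q(t)}(u\wedge u_p)(\cdot,t+h)-2h\,\Theta(p(t),t)+O(r).
\end{equation}
At $t=t_2$ the integral is $O(r)$, since the arc has diameter $O(r)$ and bounded length.

\step{3: the term $h\Theta$} Suppose $h>0$. The oscillation of $\Theta$ over a period is bounded by its value at $t_1$, by the maximum principle for $\Theta(q)-\Theta(p)$ on $|q-p|\le1$. Let $e=v/|v|$. The function $S(t)=\max e\cdot u(\cdot,t)$ is bounded and nonincreasing. Divide $[t_1,t_2]$ into at most $C/r$ intervals $[t',t'']$ on each of which $S$ drops by at most $|v|/4$.

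On such an interval, take a generic $e'$ close to $e$ and a maximum point of $e'\cdot u(\cdot,t'')$. Follow its tangent direction backward by Lemma~\ref{trace}. Along this path $\Theta$ is constant. The point remains a local maximum of $e'\cdot u$, so $e'\cdot u$ is nonincreasing in time, and $e\cdot u\ge S(t'')-|v|/4$. If $p(t)$ met this path modulo $1$, we would have
\[
e\cdot u(q(t),t+h)\ge S(t'')+\tfrac34|v|>S(t'),
\]
which is impossible. Hence $\Theta(p(t),t)$ oscillates by at most $C$ on $[t',t'']$. Altogether,
\[
h\,|\Theta(p(t_2),t_2)-\Theta(p(t_1),t_1)|\le Ch/r\le C/M .
\]

We now integrate \eqref{action} over $[t_1,t_2]$, use \eqref{action2}, and let $r\to0$. A subsequence of the arcs between $p(t_1)$ and $q(t_1)$ converges uniformly, with bounded length, to a loop of the limit curve at time $t_1$. This loop satisfies \eqref{goal}.
\end{proof}

Theorem~\ref{loops} can be applied at every regular time, so that before each singular time which ends a regular interval there are loops of arbitrarily small nonzero area. The constant is optimal: for a simple curve the only loop is the curve itself, and Theorem~\ref{main}(ii) shows that equality holds. The curves in Theorem~\ref{sharp} with infinitely many singular times have infinitely many self-contacts. We do not know whether, for every norm, $\Sigma$ is finite when $u_0$ has only finitely many.

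\end{document}
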